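\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\snr}{\mathrm{snr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The spectral edge of general kernel matrices and\\ the phase transition of the connection graph Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Connection graph Laplacian (CGL) methods are known to be consistent when the noise is weak enough for every pair of images to be aligned. We determine what they do when no pair can be aligned. The main step is a theorem about the matrix $(f(Y_i,Y_j))_{i\ne j}$, where the $Y_i$ are independent points of an arbitrary space and $f$ is a Hermitian kernel subject only to moment conditions. We bound its largest eigenvalue, with no loss of a constant factor, by a variational formula involving the integral operator of $f$. For homogeneous kernels the bound is attained, and we also find the limiting spectrum, the outliers and their eigenvectors. For the CGL of class averaging this gives an explicit threshold. Below it the leading eigenvector is uncorrelated with the clean images, and above it we compute the correlation exactly.
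\end{abstract}

\section{Introduction}

Many spectral methods start from a matrix whose $(i,j)$ entry is computed from observations $i$ and $j$ alone. The connection graph Laplacian \cite{SW} is designed for observations that are meaningful only up to a group action. Each of its entries has two ingredients:
\begin{enumerate}
\item an \emph{affinity} $w_{ij}\ge0$, which is large when the two observations agree well after alignment;
\item a \emph{connection} $r_{ij}$, the group element that achieves the alignment.
\end{enumerate}
One forms $L_0=D^{-1}(w_{ij}r_{ij}1_{i\ne j})$, where $D_{ii}=\sum_{j\neq i}w_{ij}$, and keeps the leading eigenvectors. We ask when these eigenvectors reflect the signal and when they reflect only the noise.

\medskip\noindent\textbf{Class averaging.} In cryo-electron microscopy one observes $n$ images $I_i=S_i+\sigma Z_i$ with $p$ pixels. The clean image $S_i$ has bounded norm and an unknown in-plane rotation, and $Z_i$ is standard Gaussian. The connection $r_{ij}$ is the rotation that maximizes the correlation of $I_i$ and $I_j$. The eigenvectors of $L_0$ are used to align and group the images before averaging them \cite{SZSH}.

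\medskip\noindent\textbf{Weak noise and strong noise.} El Karoui and Wu \cite{EKW} proved that $L_0$ is close to its noise-free counterpart when, roughly, $\sigma^2\sqrt{p\log n}\to0$. In that regime every alignment is nearly correct. The method is of most interest beyond it, where most alignments are wrong and one hopes that the eigenvectors survive nonetheless.

The usual analysis of that situation replaces the wrong alignments by independent uniform rotations \cite{Singer,SZSH}. The actual errors are not independent, since all $n^2$ of them are functions of $n$ noise vectors. The resulting random matrix problem was raised in \cite{EKW2}, which studies the bulk spectrum of matrices with dependent blocks. To decide whether a signal is visible one needs the \emph{edge} of the spectrum. Sharp results on the edge of kernel matrices concern functions of a single inner product, and they rely on that structure. An optimal alignment is a discontinuous function of many inner products.

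\medskip\noindent\textbf{Results.} We treat the edge problem without any structural assumption on the kernel. Let $F=(f(Y_i,Y_j)1_{i\neq j})$ with $Y_i$ i.i.d.\ of law $\mu$. Let $T$ be the operator with kernel $f$ on $L^2(n\mu)$, and let $f_x=f(\cdot,x)$. Under moment conditions, Theorem \ref{thm:edge} shows that
\begin{equation}\label{eq:intro}
\lambda_1(F)\le \sup_x\Big\{s(x)+\ip{f_x}{(s-T)^{-1}f_x}\Big\}+o_P(1)
\end{equation}
for every bounded function $s$ such that $s$ and $s-T$ are uniformly positive. When the spectral measure of $T$ at $f_x$ is asymptotically independent of $x$, Theorem \ref{thm:hom} shows that the best such bound is attained. It also identifies the bulk, the outliers and their eigenvectors.

Theorem \ref{thm:cgl} applies this to class averaging, with $\sigma$ fixed and $n$ proportional to $p$. The noise variance is then larger than \cite{EKW} allows by a factor of more than $\sqrt p$, and each $r_{ij}$ is asymptotically uniform. On a polar grid with $\ell$ rings, the leading eigenvector is informative if and only if
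\[
\lim \frac n\ell>\frac1{\snr^2}+\frac{\rho^{-2}-1}{(1+\snr)^2}.
\]
Here $\snr$ is the signal-to-noise ratio at the first angular frequency, and $\rho$ is an explicit constant determined by the affinity and the number of rays.

\medskip\noindent\textbf{The method.} A Hermitian matrix is positive when Gaussian elimination produces positive pivots. We eliminate the sample points one at a time, and represent the points not yet seen by a continuous medium that is withdrawn at the rate at which points arrive. The Schur complement is then an exact martingale. Its growth is governed by one Riccati inequality, which keeps the pivots under control up to the true edge.

Section \ref{sec:theory} contains the general theorems and their application to the CGL. Section \ref{sec:graphs} evaluates the threshold for specific graphs. The martingale argument is in the Appendix.

\medskip\noindent\textbf{Notation.} Eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ are listed in decreasing order. For a compact operator we list the positive ones and pad with zeros. The operator norm is $\|\cdot\|$, the Euclidean norm of a vector or tensor is $|\cdot|$, and $\preceq$ is the semidefinite order. Inner products are conjugate-linear in the first argument. Functions act on $L^2$ by multiplication. Limits are taken as $n\to\infty$, and constants $C$ do not depend on $n$.

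\section{Theory}\label{sec:theory}

\subsection{A general bound on the edge}

Let $Y_1,\dots,Y_n$ be i.i.d.\ points of a probability space $(\Omega,\mu)$. Let $f$ be measurable with $f(y,x)=\overline{f(x,y)}$. All these objects may depend on $n$. Put
\[
\nu=n\mu,\qquad F_{ij}=f(Y_i,Y_j)1_{i\ne j},\qquad f_x=f(\cdot,x),\qquad (T\phi)(x)=\int f(x,y)\phi(y)\,\nu(dy).
\]
The norms $\|\cdot\|_r$ and the inner product of functions refer to $\nu$. A property holds for \emph{typical} $x$ if it holds outside a set of $\nu$-measure $O(n^{-4})$. With probability tending to one, all sample points are typical.

\paragraph{Assumption G1.} There are constants $\kappa\in(0,1]$ and $q\ge100/\kappa$ such that
\[
\|T\|=O(1),\qquad \|f\|_{L^q(\nu\otimes\nu)}=O(n^{-\kappa}),\qquad \|T\|_{L^2(\nu)\to L^q(\nu)}=O(n^{-\kappa}).
\]
We call $\phi$ \emph{delocalized} if $\|\phi\|_2=O(1)$ and $\|\phi\|_q=O(n^{-\kappa})$. We write $\phi(Y)$ for the vector $(\phi(Y_i))_i$.

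\medskip\noindent\textbf{Comment.} The first condition fixes the scale. The second says that single entries are small, and it allows entries far larger than $n^{-1/2}$. The third cannot be dropped. To see this, let $\mu$ be uniform on $n$ points and let $\sqrt n f$ be a symmetric Hadamard matrix. Then $\|T\|=\|f_x\|_2=1$, but a point that is sampled $k$ times forces $\|F\|\gtrsim\sqrt k$, and the largest multiplicity diverges.

\medskip
The following proposition is the core of the paper. It is stated for a Poisson sample, and is proved in the Appendix.

\begin{proposition}\label{prop:core}
Let $\nu$ have total mass in $[n/2,2n]$, let the $Y_i$ be the points of a Poisson process of intensity $\nu$, and assume G1. Suppose that $T\preceq 1-1/K$ for a constant $K>1$, and set $R=(1-T)^{-1}$. Suppose also that there is $\omega:\Omega\to[1/K,K]$ with
\begin{equation}\label{eq:stab}
\int|Rf_x|^2\,\omega\,d\nu\le(1-1/K)\,\omega(x)\qquad\text{for typical }x.
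\end{equation}
Let $A=\diag(1+\ip{f_{Y_i}}{Rf_{Y_i}})$. Then:
\begin{enumerate}
\item[(i)] $\lambda_1(F-A)\le o_P(1)$.
\item[(ii)] For delocalized $\phi$ and fixed $\delta>0$, on the event $A-F\succeq\delta$,
\[
\phi(Y)^*(A-F)^{-1}\phi(Y)=\ip{\phi}{R\phi}+o_P(1).
\]
\end{enumerate}
The errors are uniform over all data that satisfy the hypotheses with given constants.
\end{proposition}

To return to a fixed sample size, put $\nu_\pm=(1\pm n^{-1/3})\nu$. A sample of size $n$, or of size $n-1$, can be coupled with Poisson samples of intensities $\nu_-$ and $\nu_+$ so that it lies between them with probability tending to one. Replacing $\nu$ by $\nu_\pm$ multiplies $T$ and all inner products by $1+o(1)$.

\begin{theorem}\label{thm:edge}
Assume G1. Let $K$ be a constant, and let $s:\Omega\to[1/K,K]$ satisfy $s-T\succeq1/K$. If $z\le K$ and
\[
s(x)+\ip{f_x}{(s-T)^{-1}f_x}\le z\qquad\text{for typical }x,
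\]
then $\lambda_1(F)\le z+o_P(1)$.
\end{theorem}

\begin{proof}
The hypothesis gives $\|f_x\|_2\le C$ on the typical set $\Omega_0$. It therefore holds for $\nu_+$ too, with $2K$ and $z+o(1)$ in place of $K$ and $z$. Since $\lambda_1$ increases when points are added, it suffices to treat the Poisson sample of intensity $\nu_+$.

Fix $\delta\in(0,1)$. For bounded functions $s'\ge s$ define
\[
\mathcal G(s')(x)=z+2\delta-\ip{f_x}{(s'-T)^{-1}f_x}\ \text{ on }\Omega_0,\qquad \mathcal G(s')=s+\delta\ \text{ off }\Omega_0.
\]
This map is increasing and bounded above, and $\mathcal G(s)\ge s+\delta$ for large $n$. Its iterates from $s$ increase to a limit $s_*$. The resolvents converge strongly, so $s_*$ is a fixed point. Put $\eta=s_*-s\in[\delta,C]$ and $R_*=(s_*-T)^{-1}$. Then
\[
(s-T)^{-1}=R_*+R_*\eta R_*+R_*\eta(s-T)^{-1}\eta R_*\succeq R_*+R_*\eta R_*.
\]
Hence, for $x\in\Omega_0$,
\[
\int|R_*f_x|^2\eta\,d\nu_+\le\mathcal G(s_*)(x)-\mathcal G(s)(x)\le\eta(x)-\delta .
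\]
This is \eqref{eq:stab} for the kernel $f(x,y)/\sqrt{s_*(x)s_*(y)}$ and the weight $\omega=\eta/s_*$, with a constant depending on $\delta$. For this kernel the diagonal matrix $A$ has entries $(z+2\delta)/s_*(Y_i)$. Proposition \ref{prop:core}(i) gives $\lambda_1(F)\le z+2\delta+o_P(1)$, and $\delta$ is arbitrary.
\end{proof}

Applying the theorem to $-f$ bounds the smallest eigenvalue.

\subsection{Bulk, outliers and eigenvectors for homogeneous kernels}

\paragraph{Assumption A0.} There is a nonzero, finite, compactly supported measure $\Lambda$ on $\R$ such that, uniformly over one typical set,
\[
\ip{f_x}{T^jf_x}\to\int\lambda^j\,\Lambda(d\lambda)\qquad\text{for each }j\ge0.
\]
Define
\[
\psi(s)=s+\int\frac{\Lambda(d\lambda)}{s-\lambda},\qquad s>\max(0,\sup\operatorname{supp}\Lambda).
\]
This function is strictly convex.

\paragraph{Assumption A1.} The function $\psi$ has a critical point $s_0$. For each $k$, $\lambda_k(T)$ has a limit $\theta_k$, and $\theta_k\le s_0$ for some $k$.

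\medskip
Let $\phi_k$ and $v_k$ be orthonormal eigenvectors of $T$ and $F$ for their $k$-th eigenvalues.

\begin{theorem}\label{thm:hom}
Under G1, A0 and A1, the following limits hold in probability.
\begin{enumerate}
\item[(a)] The empirical spectral distribution of $F$ converges weakly to the law $\mathfrak m$ determined by $\int(\psi(s)-\lambda)^{-1}\mathfrak m(d\lambda)=1/s$ for $s>s_0$. Its support has right endpoint $\psi(s_0)$.
\item[(b)] For each fixed $k$, $\lambda_k(F)\to\psi(\max(\theta_k,s_0))$.
\item[(c)] Let $\phi$ be delocalized. If $\theta_k\le s_0$, then $v_k^*\phi(Y)\to0$. If $\theta_k>s_0$, then
\[
\sum_{j:\,\theta_j=\theta_k}\Big(|v_j^*\phi(Y)|^2-\psi'(\theta_k)|\ip{\phi_j}{\phi}|^2\Big)\to0.
\]
\end{enumerate}
The conclusions are unchanged if a Hermitian matrix of norm $o_P(1)$ is added to $F$.
\end{theorem}

\begin{proof}
\emph{Step 1: the upper bound in (b).} If $\theta_j>s_0$, then $\phi_j=T\phi_j/\lambda_j(T)$ is delocalized. In particular $|\phi_j(x)|\le n^{-\kappa/2}$ for typical $x$. Let $f'$ be obtained from $f$ by subtracting $\lambda_j(T)\phi_j(x)\overline{\phi_j(y)}$ for all $j<k$ with $\theta_j>s_0$.

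The kernel $f'$ satisfies G1, and its operator has $\limsup\lambda_1(T')\le\max(\theta_k,s_0)$. The spectral measure of $T'$ at $f'_x$ is that of $T$ at $f_x$ with finitely many atoms of mass $o(1)$ removed. By A0 it converges weakly to $\Lambda$, uniformly over typical $x$. So Theorem \ref{thm:edge}, with any constant $s>\max(\theta_k,s_0)$, gives $\lambda_1(F')\le\psi(s)+o_P(1)$.

The difference $F-F'$ is a matrix of rank less than $k$ plus a diagonal matrix of norm $o_P(1)$. Weyl's inequality gives the upper bound in (b). Theorem \ref{thm:edge} applied to $\pm f$ also shows that $\|F\|\le C$ with probability tending to one, and its proof shows the same for the Poisson samples.

\emph{Step 2: resolvents.} Let $s$ be a large constant. Apply Proposition \ref{prop:core}(ii) to $f/s$, with $\omega=1$ and intensities $\nu_\pm$. By A0, $sA=\psi(s)+o_P(1)$, and $\psi(s)-F\succeq1$ by Step 1. For both Poisson samples we obtain
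\begin{equation}\label{eq:iso}
\phi(Y)^*(\psi(s)-F)^{-1}\phi(Y)=\ip{\phi}{(s-T)^{-1}\phi}+o_P(1).
\end{equation}
The left side equals $\max_c\{2\operatorname{Re}c^*\phi(Y)-c^*(\psi(s)-F)c\}$, which increases when points are added. So \eqref{eq:iso} holds for samples of size $n$ or $n-1$.

With probability tending to one, $\|f_{Y_1}\|_2\le C$ and $\|f_{Y_1}\|_q\le n^{-\kappa}$. Condition on $Y_1$ and apply \eqref{eq:iso} to $\phi=f_{Y_1}$ and the other $n-1$ points. The Schur complement formula gives $[(\psi(s)-F)^{-1}]_{11}\to1/s$. By exchangeability and boundedness,
\begin{equation}\label{eq:trace}
n^{-1}\tr(\psi(s)-F)^{-1}\to1/s .
\end{equation}

\emph{Step 3: inversion.} Let $\zeta$ and $\hat\zeta$ be finite, compactly supported measures, where $\zeta$ restricted to $(s_0,\infty)$ consists of finitely many atoms. Suppose that for all large $s$
\[
\int\frac{\hat\zeta(d\lambda)}{\psi(s)-\lambda}=\int\frac{\zeta(d\lambda)}{s-\lambda}.
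\]
The inverse $s(z)$ of $\psi$ is real analytic on $(\psi(s_0),\infty)$. So the Stieltjes transform of $\hat\zeta$ continues meromorphically across this half-line, and is real on it. Its poles are the points $\psi(\theta)$ with $\theta>s_0$ an atom of $\zeta$, and the residues are $\psi'(\theta)\zeta(\{\theta\})$. There is no atom at $\psi(s_0)$, because $(\psi(s)-\psi(s_0))/(s-s_0)\to0$ as $s\downarrow s_0$. Thus
\begin{equation}\label{eq:atoms}
\hat\zeta\big|_{[\psi(s_0),\infty)}=\sum_{\theta>s_0}\psi'(\theta)\,\zeta(\{\theta\})\,\delta_{\psi(\theta)} .
\end{equation}

\emph{Step 4: conclusion.} We may pass to subsequences along which \eqref{eq:iso} and \eqref{eq:trace} hold almost surely for all large rational $s$. By \eqref{eq:trace}, the empirical spectral distribution converges to a law $\mathfrak m$ to which Step 3 applies with $\zeta=\delta_0$. So $\mathfrak m$ has no mass above $\psi(s_0)$. This point belongs to the support, since the derivative of $1/s(z)$ diverges as $z\downarrow\psi(s_0)$. This proves (a), and also the lower bound in (b) when $\theta_k\le s_0$.

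For delocalized $\phi$, let $\zeta$ be a subsequential limit of the spectral measure of $T$ at $\phi$. By \eqref{eq:iso}, the spectral measure of $F$ at $\phi(Y)$ converges to the corresponding $\hat\zeta$.

Suppose $\theta_k>s_0$. For small $\delta>0$, let $\Pi$ be the spectral projection of $F$ on $(\psi(\theta_k)-\delta,\infty)$. For $\phi=\sum_{j\le k}c_j\phi_j$, \eqref{eq:atoms} gives
\[
|\Pi\phi(Y)|^2\to\sum_{j\le k}\psi'(\theta_j)|c_j|^2.
\]
The limit is a positive definite form in $c$, so $\Pi$ has rank at least $k$. This completes (b). Part (c) follows from (b) and \eqref{eq:atoms}.

Finally, a perturbation of norm $o_P(1)$ preserves the conclusion of Step 1, \eqref{eq:iso} and \eqref{eq:trace}. Step 4 used nothing else.
\end{proof}

\paragraph{Example: Gram matrices without independent coordinates.} Let $Y\in\R^p$ satisfy $\E YY^\top=\mathrm{Id}$ and $\E|Y^\top v|^{400}\le C|v|^{400}$ for all $v$. Suppose that $|Y|^2/p\to1$ uniformly on a typical set and that $n/p\to\gamma\in(0,\infty)$. For $f(x,y)=x^\top y/\sqrt{np}$, the operator $T$ is $\sqrt{n/p}$ times the projection on linear functions. Assumption G1 holds with $\kappa=1/4$ and $q=400$, and $\Lambda=\delta_{\sqrt\gamma}$. Hence $\lambda_1(F)\to2+\sqrt\gamma$. Equivalently, the largest eigenvalue of the sample covariance matrix tends to $(1+\gamma^{-1/2})^2$. No concentration of general quadratic forms in $Y$ is needed.

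\subsection{The alignment kernel under strong noise}\label{sec:align}

We use the exact rotations of \cite{EKW}. Images are sampled on a polar grid with $m\ge3$ rays and $\ell$ rings, so $p=m\ell$. The orthogonal matrix $O$ shifts the rays cyclically. For $g\in\mathbb Z_m$ put $\chi(g)=e^{2\pi i g/m}$. The matrix $P=m^{-1}\sum_g\chi(g)O^g$ is the orthogonal projection on the first angular frequency, and has rank $\ell$.

We observe i.i.d.\ images $I_i=S_i+\sigma Z_i$, where $Z_i\sim\mathcal N(0,\mathrm{Id}_p)$ is independent of $S_i$. Define
\[
c_g(I,I')=\frac{I^\top O^gI'}{\sigma^2\sqrt p},\qquad \Phi(c)=w_n\big(\max_gc_g\big)\,\chi\big(\operatorname*{arg\,max}_gc_g\big),
\]
with $\Phi=0$ at ties. The affinity is $w_{ij}=w_n(\max_gc_g(I_i,I_j))$, and $w_{ij}r_{ij}=\Phi(c(I_i,I_j))$. This kernel is Hermitian. The maximizing $g$ is the rotation that attains the rotationally invariant distance $\min_g|I_i-O^gI_j|$.

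\paragraph{Assumption A2.} The numbers $m$ and $\sigma$ are fixed, and $n/\ell\to\gamma\in(0,\infty)$. The clean images satisfy $|S|\le C$. The matrix $\Sigma=P\,\E[SS^\top]P$ satisfies $\lambda_k(\Sigma)/\sigma^2\to\snr_k$ for each $k$. Finally $0\le w_n(t)\le Ce^{C|t|}$, and $w_n\to w$ almost everywhere, where $w$ is not almost everywhere zero.

\medskip
Let $M$ and $\bar c$ be the maximum and the mean of $m$ independent standard normal variables. Set
\begin{equation}\label{eq:rho}
\rho=\frac{\sqrt m}{m-1}\,\frac{\E[w(M)(M-\bar c)]}{\sqrt{\E w(M)^2}} .
\end{equation}
By rescaling $S$ and $w_n$, we assume in the proofs that $\sigma=1$ and $\E w(M)^2=1$.

To interpret $\rho$, let $c$ be standard normal. Given the maximizer, the other coordinates of $c$ are exchangeable. Since $\sum_g\chi(g)=0$, it follows that $\E[\Phi(c)c_g]\to\rho\,\chi(g)/\sqrt m$. So the linear part of $\Phi$ is asymptotically
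\[
\Phi^{\rm lin}(c)=\frac\rho{\sqrt m}\sum_g\chi(g)c_g,\qquad\text{and}\qquad \Phi^{\rm lin}(c(I,I'))=\frac{\rho}{\sqrt\ell}\,I^\top PI' .
\]
Thus $\rho^2$ is the fraction of the variance of $\Phi$ that is explained linearly. We have $0<\rho<1$, because the phase of $\Phi$ takes only $m$ values.

Let $\mu$ be the law of $(S,Z)$, and let $\mathcal K$ be the operator on $L^2(\mu)$ with kernel $\Phi(c(I,I'))$. Define $V:\operatorname{ran}P\to L^2(\mu)$ by $Ve=I^\top e$. Then $V^*u=P\,\E[Iu]$ and $V^*V=P+\Sigma$. The kernel $\Phi^{\rm lin}$ has operator $\rho\,\ell^{-1/2}VV^*$.

\begin{lemma}\label{lem:align}
Under A2, the following hold for each fixed $r\ge2$.
\begin{enumerate}
\item[(i)] $\|\Phi(c(I,I'))\|_{L^r(\mu\otimes\mu)}=O(1)$ and $\|\mathcal K\|_{L^2(\mu)\to L^r(\mu)}=O(p^{-1/2})$.
\item[(ii)] $\|\mathcal K-\rho\,\ell^{-1/2}VV^*\|=o(p^{-1/2})$.
\item[(iii)] Uniformly over typical images $y$, the function $\Phi_y=\Phi(c(\cdot,y))$ satisfies $\E|\Phi_y|\to\E w(M)$, $\E|\Phi_y|^2\to1$ and $|V^*\Phi_y-\rho\,\ell^{-1/2}Py|\to0$. Moreover $|Py|^2/\ell\to1$ and $|\Sigma y|^2/\ell\to0$.
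\end{enumerate}
\end{lemma}

\begin{proof}
Fix an image $y$ and put $y_g=O^gy$. Then $c(I,y)=\beta+\xi$, where
\[
\beta_g=S^\top y_g/\sqrt p,\qquad \xi_g=Z^\top y_g/\sqrt p .
\]
The vector $\xi$ is Gaussian with circulant covariance $\Gamma_{gh}=y_g^\top y_h/p$. Hence $\E|\Phi_y|^r\le C\exp(C|y|^2/p)$, which gives the first bound in (i).

Now let $y$ be a random image independent of $I$, and write $L^r_y$ for norms in $y$. For fixed $S$ we have $\|\beta\|_{L^r_y}\le Cp^{-1/2}$. Call $y$ \emph{good} if $\|\Gamma-\mathrm{Id}\|\le p^{-1/3}$ and $\E_S|\beta|^2\le p^{-1/3}$. Since $\tr O^g=0$ for $g\ne0$, Gaussian moment bounds show that $y$ fails to be good with probability smaller than any power of $p$. By H\"older's inequality, such $y$ contribute negligibly to (i) and (ii). We restrict to good $y$, for which $|\beta|\le C$.

Put $\Psi=\Phi-\Phi^{\rm lin}$ and $\Psi^\sharp(\beta)=\E_\xi\Psi(\beta+\xi)$. The function $\Psi^\sharp$ has bounded second derivatives on bounded sets. A cyclic shift of $\xi$ preserves its law and multiplies $\Psi$ by $\chi(1)$, so $\Psi^\sharp(0)=0$. Also $\nabla\Psi^\sharp(0)=\Gamma^{-1}\E[\xi\Psi(\xi)]=o(1)$, by the choice of $\rho$.

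\emph{Proof of (iii).} The first two limits follow by dominated convergence. Gaussian integration by parts gives
\[
\E[I\Phi_y]=\E[S\,\Phi^\sharp(\beta)]+p^{-1/2}\sum_g\E[\partial_g\Phi^\sharp(\beta)]\,y_g=\rho\,\ell^{-1/2}Py+o(1),
\]
where $\Phi^\sharp=\Psi^\sharp+\Phi^{\rm lin}$. Finally $|Py|^2/\ell=\sum_g\chi(g)\Gamma_{0g}$ and $|\Sigma y|^2/\ell\le C\,\E_S|\beta|^2$.

\emph{Proof of (i) and (ii).} The operator $\rho\,\ell^{-1/2}VV^*$ satisfies the bound in (i), because its range consists of linear functions of the image. It remains to take $u(S,Z)$ of norm one and show that $\E[\Psi(\beta+\xi)u]$ is $O(p^{-1/2})$ in $L^r_y$ and $o(p^{-1/2})$ in $L^2_y$.

For fixed $S$, expand $u$ in Wiener chaos \cite{Janson}. The coefficients are symmetric tensors $u_k$, normalized so that $\E_Z|u|^2=\sum_k|u_k|^2$. Let $\Pi_y$ be the projection on the span of the $y_g$, so that $\Pi_y\preceq 2p^{-1}\sum_gy_gy_g^\top$. Conditional expectation given $\xi$ maps $u_k$ to $\Pi_y^{\otimes k}u_k$. Put
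\[
N_j^2=\sum_{k\ge j}|\Pi_y^{\otimes k}u_k|^2 .
\]
If $\Xi(\xi)$ has no chaos component of order less than $j$, then $|\E_Z\,\Xi u|\le(\E|\Xi|^2)^{1/2}N_j$. Also $N_1^2\le2p^{-1}\sum_{g}\sum_{k\ge1}|u_k(y_g,\cdot)|^2$. Gaussian moment bounds therefore give, for every $r$,
\begin{equation}\label{eq:N1}
\|N_1\|_{L^r_y}\le Cp^{-1/2}(\E_Z|u|^2)^{1/2}.
\end{equation}

Decompose
\[
\Psi(\beta+\xi)=\Psi^\sharp(\beta)+\big[\Psi(\beta+\xi)-\Psi^\sharp(\beta)-\Psi(\xi)\big]+\Psi(\xi).
\]
The first term is at most $o(1)|\beta|+C|\beta|^2$, so it contributes $o(p^{-1/2})$. The second is centered in $Z$. Its $L^2$ norm in $Z$ is bounded, and tends to zero when $\beta\to0$ and $n\to\infty$, by A2 and the continuity of translation. By \eqref{eq:N1} and H\"older's inequality it also contributes $o(p^{-1/2})$. So does the first chaos component of $\Psi(\xi)$, whose norm is $o(1)$.

The rest of $\Psi(\xi)$ contributes at most $C\,\E_SN_2$. This is $O(p^{-1/2})$ in $L^r_y$ by \eqref{eq:N1}, which proves (i). For (ii), note that replacing $Z$ by $OZ$ multiplies $\Psi(\xi)$, and each of its chaos components, by $\chi(1)$. In this last contribution we may therefore replace $u$ by its projection $m^{-1}\sum_j\chi(j)u(S,O^jZ)$. Then $O^\top u_2O=\overline{\chi(1)}\,u_2$, and so $\tr(u_2O^j)=0$ for all $j$. It follows that
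\[
\E_y|\Pi_y^{\otimes2}u_2|^2\le 4p^{-2}\sum_{g,h}\E_y|y_g^\top u_2y_h|^2\le Cp^{-2}|u_2|^2 .
\]
For any tensor $U$ of order three we have $\E|U(y,y,y)|^2\le Cp|U|^2$, since a partial trace of $U$ has squared norm at most $p|U|^2$. Hence, for $k\ge3$,
\[
\E_y|\Pi_y^{\otimes k}u_k|^2\le8p^{-3}\sum_{g,h,j}\E_y|u_k(y_g,y_h,y_j,\cdot)|^2\le Cp^{-2}|u_k|^2,
\]
with $C$ independent of $k$. The last contribution is thus $O(p^{-1})$ in $L^2_y$.
\end{proof}

\subsection{Consequences for the CGL}

The matrix $L_0$ is similar to a Hermitian matrix. We normalize it as
\[
\widehat L=\sqrt n\,\frac{\E w(M)}{\sqrt{\E w(M)^2}}\;D^{1/2}L_0D^{-1/2},
\]
and let $v_k$ be its $k$-th unit eigenvector. Define
\[
\psi(s)=s+\frac{1-\rho^2}{s}+\frac{\rho^2}{s-\rho\sqrt\gamma},\qquad
\gamma_k=\frac1{\snr_k^2}+\frac{\rho^{-2}-1}{(1+\snr_k)^2},
\]
with $\gamma_k=\infty$ if $\snr_k=0$. Let $s_0$ be the critical point of $\psi$ in $(\rho\sqrt\gamma,\infty)$.

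\begin{theorem}\label{thm:cgl}
Under A2, the following limits hold in probability. The empirical spectral distribution of $\widehat L$ converges to the law $\mathfrak m$ of Theorem \ref{thm:hom}, which does not depend on the signal. For each fixed $k$:
\begin{enumerate}
\item[(a)] If $\gamma\le\gamma_k$, then $\lambda_k(\widehat L)\to\psi(s_0)$. Moreover $n^{-1/2}\sum_i\overline{v_k(i)}\,\varphi(S_i)\to0$ for every uniformly bounded sequence of functions $\varphi$.
\item[(b)] If $\gamma>\gamma_k$, then $\lambda_k(\widehat L)\to\psi\big(\rho\sqrt\gamma\,(1+\snr_k)\big)>\psi(s_0)$. Suppose in addition that $\snr_k\ne\snr_j$ for all $j\ne k$, and let $e_k$ be the $k$-th unit eigenvector of $\Sigma$. Then
\[
\frac{\big|\sum_i\overline{v_k(i)}\,S_i^\top e_k\big|^2}{n\,\lambda_k(\Sigma)}\to\Big(1-\frac{\gamma_k}\gamma\Big)\frac{\snr_k}{1+\snr_k}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
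Take $f=\Phi(c(I,I'))/\sqrt n$, so that $T=\sqrt n\,\mathcal K$. By Lemma \ref{lem:align}(i), G1 holds with $\kappa=1/4$ and $q=400$. By (ii), $T=\rho\sqrt\gamma\,VV^*+o(1)$ in norm. Hence $\theta_k=\rho\sqrt\gamma\,(1+\snr_k)$. By (iii), $\|f_y\|_2^2\to1$, and for $j\ge1$
\[
\ip{f_y}{T^jf_y}=(\rho\sqrt\gamma)^j\ip{V^*\Phi_y}{(P+\Sigma)^{j-1}V^*\Phi_y}+o(1)\to\rho^2(\rho\sqrt\gamma)^j .
\]
So A0 holds with $\Lambda=(1-\rho^2)\delta_0+\rho^2\delta_{\rho\sqrt\gamma}$, which gives the stated $\psi$. Since $\tr\Sigma$ is bounded, $\snr_k\to0$ as $k\to\infty$, and A1 holds. When $\snr_k>0$, direct substitution gives $\psi'(\theta_k)=1-\gamma_k/\gamma$. Thus $\theta_k>s_0$ exactly when $\gamma>\gamma_k$.

Conditionally on $I_i$, the degree $D_{ii}$ is a sum of i.i.d.\ terms. By Lemma \ref{lem:align}, a fourth moment bound and a union bound, $\max_i|D_{ii}/n-\E w(M)|\to0$. Since $\|F\|=O_P(1)$, we get $\|\widehat L-F\|=o_P(1)$. So Theorem \ref{thm:hom} applies to $\widehat L$.

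For (a), take $\phi=\varphi(S)/\sqrt n$. For (b), take $\phi=S^\top e_k/\sqrt{n\lambda_k(\Sigma)}$. Because $\theta_k$ is isolated, $\phi_k$ differs from $Ve_k/\sqrt{n(1+\snr_k)}$, up to a phase, by $o(1)$ in $L^2(\nu)$. Hence $|\ip{\phi_k}{\phi}|^2\to\snr_k/(1+\snr_k)$.
\end{proof}

\noindent\textbf{Comment.} Suppose that the clean images are uniformly rotated copies $S_i=O^{g_i}S_0$ of one template. Then $\snr_1=\lim|PS_0|^2/\sigma^2$ and $S_i^\top e_1=|PS_0|\,\chi(g_i)$. Part (b) gives the squared correlation between the top eigenvector and the true rotations. It is positive above the threshold, although each $r_{ij}$ is asymptotically uniform given the clean images.

\medskip\noindent\textbf{Relation to earlier work.} For a fixed kernel, the spectrum of $F/n$ approximates that of the integral operator \cite{KG}. The edge problem arises when the kernel varies with $n$ and the fluctuations are as large as the signal. Smooth kernels in high dimension were linearized by El Karoui \cite{EK}. Limiting spectral distributions for functions of one inner product were found in \cite{CS,LY,DLMY}. The corresponding edges were found by Fan and Montanari \cite{FM} and, at polynomial scalings, by Kogan, Nandy and Huang \cite{KNH}. Bounds for general kernels that lose constant or logarithmic factors appear in \cite{KRM}. We know of no earlier sharp bound that is free of structural assumptions on the kernel.

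Without a connection, phase transitions were obtained for nonlinear functions of the Gram matrix of a two-class mixture \cite{LCM} and for the Gaussian affinity \cite{DW}. Perturbation bounds under bounded noise are given in \cite{AA}. Methods based on invariant moments \cite{BBK} avoid alignment and are not covered by our threshold.

Several of our ideas have precedents. Formula \eqref{eq:intro} is an analogue of Lehner's formula \cite{Lehner}, which governs sharp inequalities for Gaussian matrices and for sums of independent matrices \cite{BBvH,BvH}. Self-consistent equations of this type were derived heuristically for Euclidean random matrices \cite{GMPV}. Controlling an edge while adding one point at a time goes back to the barrier method \cite{BSS,CT}. Our martingale is related to the method of characteristics \cite{vSW}, to randomized Gaussian elimination \cite{KS} and to stochastic localization \cite{Eldan}. The passage from resolvents to outliers follows \cite{BGN}, and the Hermite projection of the kernel follows \cite{CS}.

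\medskip\noindent\textbf{Scope.} We prove that \eqref{eq:intro} is attained only for homogeneous kernels. The kernels are scalar, which covers planar rotations but not general $O(d)$ connections. Assumption G1 allows graphs of polynomial degree, but not of logarithmic degree. Theorem \ref{thm:cgl} keeps the number of rays and the limiting affinity fixed.

\section{The threshold for specific graphs}\label{sec:graphs}

\subsection{The complete graph}

The affinity used in \cite{EKW} is $\exp(-\min_g|I_i-O^gI_j|^2/\epsilon)$. It factors as
\[
e^{-|I_i|^2/\epsilon}\;e^{-|I_j|^2/\epsilon}\;\exp\Big(\frac{2\sigma^2\sqrt p}{\epsilon}\max_gc_g(I_i,I_j)\Big).
\]
Take a deterministic bandwidth $\epsilon$ of order $p$, which is the order of the squared distances. The first two factors equal a constant times $1+o_P(1)$, uniformly in $i$ and $j$. They change $\widehat L$ by $o_P(1)$ in norm. The third factor satisfies A2 with $w=1$. Theorem \ref{thm:cgl} therefore describes this algorithm, with
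\[
\rho^2=\frac{m\,(\E M)^2}{(m-1)^2},
\]
which behaves like $2\log m/m$ for large $m$.

\subsection{Keeping only near neighbors}

El Karoui and Wu recommended the complete graph over the nearest neighbor graph, and left a systematic comparison open. Consider the graph that keeps the fraction $\alpha$ of pairs with the highest correlation. In the limit this means $w(t)=1_{t>t_0}$ with $\PP(M>t_0)=\alpha$. By \eqref{eq:rho},
\[
\rho^2=\frac{m\,\alpha}{(m-1)^2}\,\E[M-\bar c\mid M>t_0]^2\sim\frac{2\alpha\log(1/\alpha)}m\qquad(\alpha\to0).
\]
For small $\alpha$, the critical sample size is thus asymptotic to $p/\big(2\alpha\log(1/\alpha)(1+\snr)^2\big)$. This supports their recommendation and measures the cost of strong sparsification.

\subsection{Two benchmarks}

Principal component analysis of the vectors $PI_i$ detects a signal when $\gamma>\snr^{-2}$ \cite{BBP}. Since $\rho<1$, the CGL threshold is strictly larger for every affinity allowed by A2. The second term of $\gamma_k$ is the price of reducing each pair of images to one rotation and one weight.

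If the alignment errors were independent, $F$ would behave like a Wigner matrix with a spike of size $\rho\sqrt\gamma\,\snr$. That heuristic predicts a semicircular bulk and the threshold $\gamma>(\rho\,\snr)^{-2}$. Theorem \ref{thm:cgl} shows that both predictions are wrong. The bulk has a Marchenko--Pastur component, and the true threshold is strictly smaller.

\appendix
\section{Proof of Proposition \ref{prop:core}}

\subsection{Reduction to a finite space}

Fix $n$. Take increasing finite partitions of $\Omega$ that generate a $\sigma$-field for which $f$, $\omega$ and $\phi$ are measurable. Replace these functions by their conditional expectations. Conditional expectation contracts every $L^r$ and compresses $T$. So G1, delocalization, and the bounds on $T$ and $\omega$ are preserved.

As the partitions refine, $f$ converges in $L^q(\nu\otimes\nu)$. Hence $T$ and $R$ converge in norm, and $x\mapsto f_x\in L^2(\nu)$ converges in measure. For a fine enough partition, \eqref{eq:stab} therefore holds with $2K$ in place of $K$, outside a set of measure $O(n^{-4})$. Also $F$, $A$ and $\phi(Y)$ converge in probability.

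It thus suffices to treat a finite set $\Omega$ of sites with positive mass, provided that no estimate depends on the number of sites. Several sample points may fall on the same site.

\subsection{The elimination process}

Give the points independent uniform arrival times in $[0,1]$. They then form a Poisson process $\mathcal N$ of intensity $\nu(dx)\,dt$. Let $\widetilde{\mathcal N}=\mathcal N-\nu\otimes dt$. We run the process up to time $t_1=1-n^{-3}$.

Each site $x$ will have a \emph{freezing time} $\tau_x$, defined below. The sites of $\Omega_t=\{x:\tau_x>t\}$ are \emph{active}. A point that arrives at an active site is \emph{accepted}, and any other point is \emph{lost}. The density of the medium is $\pi_t(x)=1-\min(t,\tau_x)$.

Suppose that $Y_1,\dots,Y_j$ have been accepted by time $t$, and have been assigned numbers $a_1,\dots,a_j$. Let $F$ be their kernel matrix. On $\C^j\oplus L^2(\nu)$ define
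\[
\mathcal L_t=\begin{pmatrix}\diag(a_i)-F&-B\\-B^*&\pi_t^{-1}-T\end{pmatrix},\qquad (Bh)_i=\ip{f_{Y_i}}{h}.
\]
For a function $\phi$ put $J\phi=(\phi(Y),\phi)$, and set
\[
Q_t(\phi,\phi')=\ip{J\phi}{\mathcal L_t^{-1}J\phi'},\qquad u_t^\phi(y)=\phi(y)+Q_t(f_y,\phi),\qquad H_t(y,x)=u_t^{f_x}(y).
\]
The kernel $H_t$ is Hermitian. Initially $Q_0(\phi,\phi')=\ip{\phi}{R\phi'}$, $u_0^\phi=R\phi$ and $H_0=RT$.

A point accepted at site $x$ at time $t$ is assigned the number $a=1+Q_{t-}(f_x,f_x)$. The operator $\mathcal L$ is then bordered by the column $-Jf_x$ and the diagonal entry $a$. The Schur complement equals $1$, so positivity is preserved. By block inversion, $Q(\phi,\phi')$ increases by $\overline{u^\phi(x)}\,u^{\phi'}(x)$.

Between arrivals, $\partial_t\mathcal L_t=0\oplus\pi_t^{-2}1_{\Omega_t}\succeq0$, so positivity is again preserved. The second block row of the equation $\mathcal L_t(c,h)=J\phi$ reads $h=\pi_tu_t^\phi$. Differentiating the inverse gives
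\[
\partial_tQ_t(\phi,\phi')=-\int_{\Omega_t}\overline{u_t^\phi}\,u_t^{\phi'}\,d\nu .
\]
This drift exactly compensates the jumps. Since $\mathcal L_0=1-T\succ0$, we have $\mathcal L_t\succ0$ at all times. Writing $u=u^\phi$ and $h_x=H(\cdot,x)$, we obtain
\begin{equation}\label{eq:sde}
dQ(\phi,\phi)=\int|u(x)|^2\,\widetilde{\mathcal N}(dx,dt),\qquad
du=\int u(x)h_x\,\widetilde{\mathcal N}(dx,dt),\qquad
dH=\int h_xh_x^*\,\widetilde{\mathcal N}(dx,dt).
\end{equation}
The integrals run over active sites, and the integrands are evaluated at $t-$.

These equations are closed on the active set. From now on, at positive times, we restrict $u_t$ and $H_t$ to $\Omega_t$ and take all norms and traces there. Freezing a site can only decrease the $L^r$ norms of $u$ and the traces of even powers of $H$.

\paragraph{The freezing rule.} Put $\eta=n^{-\kappa/8}$ and $\vartheta=1-1/(2K)$. For a function $\phi$ let $W_t=\int|u_t^\phi|^2\omega\,d\nu$. Let $\tau(\phi)$ be the first time at which one of the following holds:
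\begin{equation}\label{eq:stop}
\|u_t^\phi\|_q\ge n^{-\kappa/2},\qquad W_t\ge\frac{W_0+2\eta}{1-\vartheta t},\qquad |Q_t(\phi,\phi)-Q_0(\phi,\phi)|\ge\eta .
\end{equation}
Set $\tau_x=0$ if $x$ violates \eqref{eq:stab}, and $\tau_x=\tau(f_x)$ otherwise. At each time the conditions are tested before any site is removed. There are finitely many arrivals and freezings, so the process is well defined.

By \eqref{eq:stab}, for large $n$ every active site satisfies
\begin{equation}\label{eq:active}
\int|h_x|^2\omega\,d\nu\le\frac{\vartheta}{1-\vartheta t}\,\omega(x),\qquad \|h_x\|_2\le C,\qquad\|h_x\|_q\le1 .
\end{equation}

\subsection{Two estimates}

Fix an integer $b\ge4/\kappa$. Let $\tau_*$ be the first time at which $\|H_t\|\ge n^{1/b}$, or $t_1$ if this does not occur earlier.

\begin{lemma}\label{lem:op}
$\PP(\tau_*<t_1)\le C/n$.
\end{lemma}

\begin{proof}
For a vector $h$, the remainder
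\[
\tr(H+hh^*)^{2b}-\tr H^{2b}-2b\ip{h}{H^{2b-1}h}
\]
is a sum of boundedly many products $\prod_{i=1}^j\ip{h}{H^{k_i}h}$, with $j\ge2$ and $\sum_i k_i=2b-j$. Apply H\"older's inequality to the spectral measure of $H$ at $h$. When $\|h\|_2\le C$, each product is at most $C\ip{h}{(1+H^{2b-2})h}$ in absolute value.

Now $\int h_xh_x^*\,\nu(dx)=H^2$, and $\tr H^2\le Cn$ by \eqref{eq:active}. By \eqref{eq:sde}, the drift of $\tr H^{2b}$ is therefore at most $C(n+\tr H^{2b})$. So $e^{-Ct}(n+\tr H_t^{2b})$ is a nonnegative supermartingale. On the active set its initial value is at most $Cn$, because $\|H_0\|\le C$. The maximal inequality at level $n^2$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:phi}
If $\|R\phi\|_2\le C$, then $\PP(\tau(\phi)\le\tau_*)\le Cn^{\kappa q/2}\|R\phi\|_q^q+Cn^{-6}$.
\end{lemma}

\begin{proof}
We treat the conditions in \eqref{eq:stop} in turn.

\emph{The $L^q$ norm.} For complex numbers $z$ and $z'$,
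\[
|z+z'|^q-|z|^q-q|z|^{q-2}\operatorname{Re}(\bar zz')\le C\big(|z|^{q-2}|z'|^2+|z'|^q\big).
\]
By \eqref{eq:sde}, the drift of $\|u\|_q^q$ is at most
\[
C\iint\Big(|u(y)|^{q-2}|u(x)|^2|H(y,x)|^2+|u(x)|^q|H(y,x)|^q\Big)\nu(dx)\nu(dy).
\]
Use $|u(y)|^{q-2}|u(x)|^2\le|u(y)|^q+|u(x)|^q$. Both $x$ and $y$ are active, so \eqref{eq:active} bounds the drift by $C\|u\|_q^q$. Hence $e^{-Ct}\|u_t\|_q^q$ is a nonnegative supermartingale. The first condition is met with probability at most $Cn^{\kappa q/2}\|R\phi\|_q^q$.

\emph{The other two conditions.} An arrival at $x$ changes $W$ by
\[
\Delta(x)=2\operatorname{Re}\big[u(x)\,\overline{(H\omega u)(x)}\big]+|u(x)|^2\int|h_x|^2\omega\,d\nu .
\]
The $\nu$-integral of the first term cancels the change of $W$ between arrivals. By \eqref{eq:active},
\begin{equation}\label{eq:gronwall}
W_t\le W_0+\int_0^t\frac{\vartheta}{1-\vartheta s}\,W_s\,ds+\mathcal M_t,\qquad \mathcal M_t=\iint\Delta\,d\widetilde{\mathcal N}.
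\end{equation}

Before time $\min(\tau(\phi),\tau_*)$ we have
\[
\|u\|_2\le C,\qquad \|u\|_q\le n^{-\kappa/2},\qquad \|H\omega u\|_2\le Cn^{1/b},\qquad \|H\omega u\|_\infty\le C.
\]
The last bound follows from \eqref{eq:active} and the Cauchy--Schwarz inequality. Let $r=2q/(q-2)\in[2,q]$. By H\"older's inequality and interpolation,
\begin{align*}
\int|\Delta|^2d\nu&\le C\|u\|_q^2\big(\|H\omega u\|_r^2+\|u\|_r^2\big)\le Cn^{-\kappa+2/b}\le Cn^{-\kappa/2},\\
\int|\Delta|^{q/2}d\nu&\le C\int\big(|u|^{q/2}+|u|^q\big)\,d\nu\le Cn^{1/2-\kappa q/4}.
\end{align*}
The jump $|u(x)|^2$ of $Q(\phi,\phi)$ obeys the same two bounds.

Kunita's inequality \cite[Theorem 4.4.23]{App} states that, for predictable $\Delta$ and $j\ge2$,
\[
\E\sup_t\Big|\iint\Delta\,d\widetilde{\mathcal N}\Big|^j\le C_j\,\E\Big[\Big(\iint|\Delta|^2\,d\nu\,dt\Big)^{j/2}+\iint|\Delta|^j\,d\nu\,dt\Big].
\]
Apply it with $j=q/2$ to $\mathcal M$ and to $Q-Q_0$, both stopped at $\min(\tau(\phi),\tau_*)$. Each supremum has $(q/2)$-th moment at most $Cn^{-\kappa q/8}$. By Markov's inequality, both suprema are less than $\eta$, except with probability $Cn^{-\kappa q/16}\le Cn^{-6}$.

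On that event the third condition is not met. Gronwall's inequality in \eqref{eq:gronwall} gives $W_t\le(W_0+\eta)/(1-\vartheta t)$, so the second is not met either.
\end{proof}

\subsection{End of the proof}

For typical $x$, \eqref{eq:stab} gives $\|Rf_x\|_2\le C$. Since $Rf_x=f_x+TRf_x$, Assumption G1 gives $\|Rf_x\|_q\le\|f_x\|_q+Cn^{-\kappa}$. Apply Lemma \ref{lem:phi} to $\phi=f_x$ and integrate over $x$. We find
\[
\E\,\nu\{x:\tau_x\le\tau_*\}\le O(n^{-4})+Cn^{1-\kappa q/2}+Cn^{-5}=O(n^{-4}).
\]
The expected number of points lost by time $\tau_*$ is at most this quantity. Together with Lemma \ref{lem:op}, this shows that the following hold with probability tending to one:
\begin{itemize}
\item $\tau_*=t_1$, no point is lost, and no point arrives after $t_1$;
\item the frozen set at time $t_1$ has $\nu$-measure at most $n^{-2}$.
\end{itemize}
On this event every sample point was accepted. The third condition in \eqref{eq:stop} gives $|a_i-A_{ii}|\le\eta$ for all $i$. The matrix $\diag(a_i)-F$ is a principal block of the positive operator $\mathcal L_{t_1}$. Hence $F\preceq A+\eta$, which proves (i).

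For (ii), let $\phi$ be delocalized. Then $\|R\phi\|_2\le C$, and $R\phi=\phi+TR\phi$ gives $\|R\phi\|_q\le Cn^{-\kappa}$. By Lemma \ref{lem:phi},
\[
Q_{t_1}(\phi,\phi)=\ip{\phi}{R\phi}+o_P(1).
\]
It remains to remove the residual medium $\pi=\pi_{t_1}$. We have $0<\pi\le1$ and $\int\pi\,d\nu\le Cn^{-2}$. So H\"older's inequality on the whole of $\Omega$ gives $\|\sqrt\pi\,h\|_2^2\le Cn^{-3/2}\|h\|_q^2$ for every $h$. Consequently $\|\sqrt\pi\,\phi\|_2$ and $\|\sqrt\pi\,T\sqrt\pi\|$ are $o(1)$. Also
\[
\|B\sqrt\pi\|^2\le Cn^{-3/2}\sum_i\|f_{Y_i}\|_q^2=O_P(n^{-1/2}).
\]
Multiply $\mathcal L_{t_1}$ on both sides by $1\oplus\sqrt\pi$. The result differs from $(A-F)\oplus1$ by $o_P(1)$ in norm. Its inverse, evaluated as a quadratic form at $(\phi(Y),\sqrt\pi\,\phi)$, equals $Q_{t_1}(\phi,\phi)$. Since $|\phi(Y)|=O_P(1)$, on the event $A-F\succeq\delta$ we conclude that
\[
Q_{t_1}(\phi,\phi)=\phi(Y)^*(A-F)^{-1}\phi(Y)+o_P(1).
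\]
This proves (ii). All constants depend only on those in the hypotheses. \qed

\end{document}
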